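\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\bits}{\{0,1\}}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\ioP}{\text{\rm i.o.-}\mathsf{P/poly}}
\newcommand{\iO}{\mathsf{iO}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\name}{\mathsf{name}}
\newcommand{\pk}{\mathit{pk}}
\newcommand{\sk}{\mathit{sk}}
\newcommand{\ek}{\mathit{ek}}
\newcommand{\ct}{\mathit{ct}}
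\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\obf}[1]{\langle #1\rangle}
\newcommand{\Pn}{\widehat{P}}

\title{A Characterization of Fully Homomorphic Encryption\\
Through Obfuscation and Statistical Zero Knowledge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fully homomorphic encryption (FHE) allows arbitrary computation on encrypted data.
It is not known to follow from indistinguishability obfuscation (iO) and one-way functions, and there is a reason for this: FHE can be broken with an oracle for statistical zero knowledge ($\SZK$), while iO yields no hard problem in $\SZK$ by black-box reductions.
We determine what has to be added to obfuscation.
Given subexponentially secure iO and one-way functions, we prove that leveled FHE exists if and only if $\SZK$ is hard in the worst case, in the sense that $\SZK\not\subseteq\ioP$.
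Quasi-polynomial worst-case hardness gives FHE with no prior bound on the depth.
The main ingredient is a technique for obfuscating samplers whose statistical error is far larger than the inverse of the size of their domain.
\end{abstract}

\section{Introduction}

Since the first construction by Gentry~\cite{Gen09}, fully homomorphic encryption has become a basic tool of cryptography.
It lets anyone turn encryptions of some bits into a short encryption of any function of those bits.
Its constructions rest on algebraic problems, most prominently learning with errors~\cite{BV11}, and it is natural to ask which general kind of hardness it requires.

For many other primitives, such questions are answered by indistinguishability obfuscation~\cite{BGI01,GGH13,JLS21}.
Together with one-way functions, iO implies public-key encryption and a long list of more advanced objects~\cite{SW14}.
Homomorphic encryption is a conspicuous exception.
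Canetti, Lin, Tessaro and Vaikuntanathan~\cite{CLTV15} obtain it from subexponentially secure iO, but they also need a suitable lossy or rerandomizable encryption scheme, such as ElGamal or Paillier.

Some additional assumption appears unavoidable.
Bogdanov and Lee~\cite{BL13} showed that homomorphic encryption can be broken with an oracle for $\SZK$.
Bitansky, Degwekar and Vaikuntanathan~\cite{BDV17} showed that iO and one-way functions do not give hard problems in $\SZK$ by black-box reductions.
These results leave a wide gap.
The known necessary condition is a worst-case separation of complexity classes, whereas the known sufficient conditions are cryptosystems with both a trapdoor and a strong statistical property.

This paper closes the gap.
We show that, in the presence of subexponentially secure iO and one-way functions, the necessary condition is already sufficient.
The hard problem in $\SZK$ needs no trapdoor, no self-reduction and no samplable distribution of hard instances.
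It does not even appear in the scheme, only in the proof of security.

\paragraph{Contributions}
We assume subexponentially secure iO and one-way functions throughout, and we consider non-uniform adversaries.
\begin{itemize}
\item We prove that leveled FHE exists if and only if $\SZK\not\subseteq\ioP$ (Theorem~\ref{thm:main}).
For instance, it suffices that graph isomorphism, which lies in $\SZK$~\cite{GMW91}, needs superpolynomial circuits at all large lengths.
\item We remove the bound on the depth if some problem in $\SZK$ needs circuits of size $2^{\omega(\log^2 m)}$ on inputs of length $m$.
\item We give a worst-case to average-case reduction from all of $\SZK$ to one fixed distinguishing problem about obfuscated pseudorandom functions (Theorem~\ref{thm:hiding}).
\item We prove a robustness theorem for obfuscated samplers (Theorem~\ref{thm:robust}).
It tolerates a statistical error that is independent of the input length of the obfuscated program, provided that the samples pass through a pseudorandom function.
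\end{itemize}

\paragraph{Related Work}
The closest earlier work is~\cite{CLTV15}.
We take from it the obfuscation of probabilistic circuits, the architecture of the scheme (decrypt, apply a gate, re-encrypt under the next key) and the method for removing the depth bound.
What we replace is its second assumption.
The necessity direction of our theorem is due to Bogdanov and Lee~\cite{BL13}; we include a short proof along the lines of Liu and Vaikuntanathan~\cite{LV16}.

Asharov and Segev~\cite{AS15} showed that even collision-resistant hashing, which follows from FHE~\cite{IKO05}, has no black-box construction from iO and one-way functions.
One line of work gets around this barrier by adding structure: Nassar~\cite{Nas26} combines iO with rerandomizable primitives to obtain, among other things, collision-resistant hashing and somewhere-extractable batch arguments.
Another line adds worst-case assumptions.
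Komargodski et al.~\cite{KMN14} derive one-way functions from iO and the hardness of $\mathsf{NP}$.
Ilango and Lombardi~\cite{IL25} develop iO as a general worst-case to average-case reduction, and obtain collision resistance from exponential nondeterministic hardness of unsatisfiability.
A recent preprint~\cite{Near26} weakens that assumption to $\mathsf{NP}\not\subseteq\text{i.o.-}\mathsf{coNP/poly}$.
Our result belongs to the second line.
To our knowledge, FHE had not previously been obtained from iO and a separation of complexity classes.

\paragraph{Outline of the Paper}
Section~\ref{sec:prelim} recalls the notions we use, and Section~\ref{sec:programs} sets up three rules for reasoning about obfuscated programs.
Section~\ref{sec:main} states the main results.
Section~\ref{sec:robust} proves the robustness theorem.
Sections~\ref{sec:suff} and~\ref{sec:nec} prove the two directions of the characterization, and Section~\ref{sec:concl} concludes.

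\paragraph{Technical Overview}
The scheme evaluates a gate with an obfuscated program that computes a bit $b$ from two ciphertexts and re-encrypts it with coins $F(b,u)$.
Here $F$ is a pseudorandom function, and $u$ is a pseudorandom string much shorter than the input of the program.
Security comes down to replacing $F(b,u)$ by $F(0,u)$, after which $b$, and hence the decryption key, is no longer needed.

An instance of a complete problem for $\SZK$ gives two samplers $X_0,X_1$ that are either almost jointly injective or almost identically distributed.
In the first case $F(X_b)$ should look like $F(b,u)$, and in the second it should hide $b$.
The difficulty is the word ``almost''.
The usual hybrid argument over all $2^N$ inputs of a program needs an error well below $2^{-N}$.
Amplifying the instance does not help, since it lengthens the samples, hence the ciphertexts, hence $N$.

We show instead that changing the probability of a single sample by $\delta$ affects the obfuscation by an amount \emph{linear} in $\delta$, so that exponentially many changes can be added up.
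To this end we add rare noise to the sampler.
The noise first blurs the probability of each sample, so that its law becomes a mixture of relatively few standard laws.
For each standard law it also adds a random number of dummy samples.
Since $F$ hides the identity of a sample, a genuine sample is then as good as one more dummy, and a random count barely changes when it is increased by one.
This last observation is familiar from differential privacy~\cite{DMNS06}.

\section{Preliminaries}\label{sec:prelim}

We write $\lambda$ for the security parameter, $\Delta$ for statistical distance and $H$ for Shannon entropy.
A circuit is identified with its output distribution on uniform inputs when convenient.
The size of a circuit counts its inputs, outputs and wires.

\subsection{Obfuscation and Encryption}

A primitive with parameter $\kappa$ is \emph{subexponentially secure} if, for some $\alpha>0$ and all large $\kappa$, no circuit of size $2^{\kappa^\alpha}$ breaks it with advantage above $2^{-\kappa^\alpha}$.
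An \emph{indistinguishability obfuscator} is a probabilistic polynomial-time algorithm $\iO$ that maps each circuit to an equivalent one, such that obfuscations of equivalent circuits of equal polynomial size are indistinguishable.

\begin{assumption}\label{ass}
Subexponentially secure indistinguishability obfuscation and subexponentially secure one-way functions exist.
\end{assumption}

Assumption~\ref{ass} is in force from now on.
It yields subexponentially secure versions of the following two primitives.
\begin{itemize}
\item \emph{Puncturable pseudorandom functions}, with any polynomial input and output lengths~\cite{HILL99,GGM86,BW13}.
From a key $K$ and a point $c$ one derives a key that evaluates $F_K$ everywhere except at $c$.
Given that key, $F_K(c)$ is indistinguishable from uniform.
\item Perfectly correct \emph{public-key encryption} of bits~\cite{SW14}.
We may assume that coins and ciphertexts have the same length, and that decryption returns a bit on every string of that length.
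\end{itemize}
Taking $\kappa$ to be a large polynomial in $\lambda$ makes the advantage of polynomial-size adversaries against any of these primitives at most $2^{-e(\lambda)}$, for any polynomial $e$ of our choice.

\begin{definition}
A \textbf{leveled FHE scheme} consists of four polynomial-time algorithms.
Key generation takes $1^\lambda$ and $1^L$ and outputs $(\pk,\sk)$, and encryption takes $\pk$ and a bit.
The deterministic algorithm $\Eval$ takes $\pk$, a circuit $C$ of fan-in two and depth at most $L$, and encryptions of the input bits of $C$.
Its result always decrypts under $\sk$ to the output bit of $C$.
The length of this result and the time to decrypt it are bounded by a polynomial in $\lambda$ alone.
For every polynomial $L$, polynomial-size adversaries given $\pk$ distinguish encryptions of $0$ and $1$ with negligible advantage.

The scheme is \textbf{unleveled} if key generation takes only $1^\lambda$ and, for every polynomial depth bound, evaluation is correct for all large $\lambda$.
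\end{definition}

\subsection{Statistical Zero Knowledge}

We regard $\SZK$ as a class of promise problems, closed under Karp reductions.
We only use the following description of it.
In the problem \emph{Entropy Difference} ($\ED$), the input is a pair of circuits with $|H(C)-H(C')|\ge1$, and the task is to tell which entropy is larger.

\begin{theorem}[Goldreich and Vadhan~\cite{GV99}]\label{thm:ed}
$\ED$ is complete for $\SZK$ under Karp reductions.
\end{theorem}

A problem \emph{needs size $S(m)$} if, for all large $m$, no smaller circuit is correct on all instances of length $m$ that satisfy the promise.
Thus $\SZK\not\subseteq\ioP$ says that some problem in $\SZK$ needs size $m^a$ for every constant $a$.

\section{Obfuscating Probabilistic Programs}\label{sec:programs}

This section isolates all the reasoning about obfuscation that the core of the proof needs.

A \emph{program} is a circuit $R$ with an input $v\in\bits^N$, random coins, and oracle gates for a function $F$.
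We fix a polynomial $s\ge\lambda$ and consider only programs of size at most $s$.
Queries are encoded injectively as $s$-bit strings, and a program reads as much of each $s$-bit answer as it needs.
We write $R[c\mapsto y]$ for the program in which the answer to the query $c$ is replaced by the constant $y$.
The \emph{obfuscation} of $R$ is
\[
\obf{R}=\iO\bigl(v\mapsto R^{F_K}(v;\,G_{K'}(v))\bigr),
\]
where $F_K$ and $G_{K'}$ are puncturable pseudorandom functions with fresh keys, and $G_{K'}(v)$ supplies the coins.
The circuit is first padded to a fixed size that accommodates the hybrids in the next proof.
We choose the parameters so that $\iO$, $F$ and $G$ have advantage at most $\zeta=2^{-s}/6$.

For a distinguisher $D$ we put $p(R)=\Pr[D(\obf R)=1]$.
Every statement about $p$ below is meant for an arbitrary polynomial bound on the size of $D$ and all sufficiently large $\lambda$, uniformly over $D$ and the programs involved.

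The first rule below is the probabilistic obfuscation theorem of~\cite{CLTV15}, and the second is the punctured programming technique of~\cite{SW14}.

\begin{lemma}\label{lem:rules}
Let $R,R'$ be programs with input length $N$ and equal output lengths.
\begin{enumerate}
\item[\textup{(R1)}] If $\Delta(R^F(v),R'^F(v))\le\varepsilon$ for every function $F$ and every $v$, then
$|p(R)-p(R')|\le 2^N(\varepsilon+2^{-s})$.
\item[\textup{(R2)}] For every query $c$ and uniform $y$, we have $|p(R)-\Ex_y p(R[c\mapsto y])|\le 2^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (R1), let $C_i$ be the deterministic circuit that runs $R'$ on inputs $v<i$ and $R$ on inputs $v\ge i$, with oracle $F_K$ and coins $G_{K'}(v)$.
To pass from $C_i$ to $C_{i+1}$, puncture $K'$ at $i$ and hardwire the output at $i$.
This preserves the function computed.
Next replace $G_{K'}(i)$ by uniform coins.
The hardwired value is now a sample of $R^{F_K}(i)$, and we exchange it for a sample of $R'^{F_K}(i)$ at cost $\varepsilon$.
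Then undo the first two steps.
Each $i$ costs $\varepsilon+4\zeta$, and the two ends of the sequence cost $2\zeta$.

For (R2), puncture $K$ at $c$ and hardwire $F_K(c)$.
Replace this value by $y$, and restore the unpunctured key, which is not used at $c$.
This costs $3\zeta$.
\end{proof}

The third rule says that a branch taken with probability $2^{-\lambda}$ may be added or removed, whatever it does.
It uses obfuscation as a worst-case to average-case reduction, as in~\cite{KMN14,IL25}.
A \emph{test gate} draws $\lambda$ fresh coins $r$ and returns $\varphi(r)$, for a circuit $\varphi$ of size at most $\lambda^2$.
For a program $R$ with test gates, $R_\varphi$ denotes the program in which they all use $\varphi$.
We write $R_{\rm rare}$ when $\varphi$ accepts only $0^\lambda$, and $R_{\rm never}$ when $\varphi$ accepts nothing.

\begin{lemma}\label{lem:rare}
There is a constant $\gamma\in(0,1)$, depending only on the one-way function, such that if $s\ge N+\lambda$ and all $R_\varphi$ have size at most $s$, then
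$|p(R_{\rm rare})-p(R_{\rm never})|\le 2^{-\lambda^\gamma}$.
\end{lemma}

\begin{proof}
Suppose the difference is larger for infinitely many $\lambda$.
By (R1) with $\varepsilon=0$, the value $p(R_\varphi)$ is within $2^{-\lambda}$ of $p(R_{\rm rare})$ if $\varphi$ has exactly one satisfying assignment.
It is within $2^{-\lambda}$ of $p(R_{\rm never})$ if $\varphi$ has none.
Estimate $p(R_\varphi)$ by sampling, compare it with a hardwired threshold, and fix coins that work for all $\varphi$.
This gives a circuit of size $2^{3\lambda^\gamma}$ that tells the two cases apart.

By the randomized reduction of Valiant and Vazirani from satisfiability to this promise problem~\cite{VV86}, and the reduction from search to decision, a circuit of size $2^{4\lambda^\gamma}$ finds satisfying assignments of all satisfiable circuits of size $\sqrt\lambda$.
It inverts the one-way function at parameter $\lfloor\lambda^a\rfloor$, for a constant $a>0$ determined by its running time.
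This is a contradiction if $\gamma<a\alpha$.
\end{proof}

\section{From Statistical Zero Knowledge to FHE and Back}\label{sec:main}

We can now state our main result.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, the following hold.
\begin{enumerate}
\item[\textup{(1)}] Leveled FHE exists if and only if $\SZK\not\subseteq\ioP$.
\item[\textup{(2)}] If some problem in $\SZK$ needs size $2^{a\log^2m}$ for every constant $a$, then unleveled FHE exists.
\end{enumerate}
\end{theorem}

The link between $\SZK$ and encryption is a distinguishing problem, which we define next.

\begin{definition}
A \textbf{source} is a pair $X=(X_0,X_1)$ of circuits that map random coins either to a string, called a \emph{label}, or to $\bot$.
It is \emph{proper} if it never outputs $\bot$.
The \emph{weights} of a label $c$ are $w_b(c)=\Pr[X_b=c]$ for $b\in\bits$.
\end{definition}

\begin{definition}
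Fix a polynomial $q$.
A \textbf{client} is a pair $(\beta,Q)$ of circuits of size at most $q$, where $\beta:\bits^N\to\bits$.
Let $\name(c)$ be the first $q$ bits of $F(c)$.
Given a client and a proper source $X$, the program $P[X]$ on input $v$ computes $b=\beta(v)$, samples $c$ from $X_b$, and outputs $Q(v,\name(c))$.
\end{definition}

Here $Q$ reads as many bits of the name as it needs.
Two sources play a special role.
For a length $n$ and uniform $u\in\bits^n$, they are
\[
\Sep_b=(b,u)\qquad\text{and}\qquad \Sh_b=(0,u).
\]
The first keeps the labels of the two bits \emph{separate}, and the second lets them \emph{share} the same labels.

\begin{example}
Let $\beta(v)$ be the first bit of $v$, let $Q$ output the name, and take $N$ much larger than $n$.
With ideal randomness and long names, $\obf{P[\Sep]}$ maps the two halves of its domain onto disjoint sets, while $\obf{P[\Sh]}$ maps them onto the same set.
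An oracle for $\SZK$ tells these apart.
The next theorem is a converse: telling them apart is as hard as all of $\SZK$.
\end{example}

\begin{theorem}[Hiding]\label{thm:hiding}
There is a polynomial $n$ such that, for every polynomial $q$ and every sufficiently large polynomial $s$, the following holds.
If some client and some $D$ satisfy
\[
g:=|p(P[\Sep])-p(P[\Sh])|\ \ge\ 24\cdot2^{-\lambda^\gamma},
\]
then a circuit of size $\poly(\lambda)/g^2$ decides $\ED$ on all pairs of circuits of size at most $\lambda/4$.
\end{theorem}

It is essential that $n$ does not depend on $q$, so that the inputs of the client may be much longer than the labels.

\section{Robustness}\label{sec:robust}

The goal of this section is the following theorem, which makes no assumption about $\SZK$.
Call a source \emph{almost injective} with $n$ coins if $X_b=f(b,r)$ for uniform $r\in\bits^n$, the values of $f$ are labels longer than $n+1$ bits, and at most a $2^{-5\lambda}$ fraction of the pairs $(b,r)$ share their image with another pair.

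\begin{theorem}[Robustness]\label{thm:robust}
Fix polynomials $\sigma_0$ and $q$, and let $s$ be a sufficiently large polynomial.
Put $\theta=3\cdot2^{-\lambda^\gamma}$.
For every client and every proper source $X$ of size at most $\sigma_0$:
\begin{enumerate}
\item[\textup{(a)}] if $\Delta(X_0,X_1)\le2^{-5\lambda}$, then $|p(P[X])-p(P[(X_0,X_0)])|\le\theta$;
\item[\textup{(b)}] if $X$ is almost injective with $n$ coins, then $|p(P[X])-p(P[\Sep])|\le\theta$.
\end{enumerate}
\end{theorem}

We proceed in three stages.
We define a noisy version of $P[X]$.
We then bound the effect on it of exchanging two labels and of changing the weights of one label.
Finally, we connect the sources in the theorem by long chains of such steps.

\subsection{Adding Noise}

Let $\sigma\ge\sigma_0$ be a polynomial bounding the sizes of all sources in Section~\ref{sec:chains}.
All their weights are multiples of $2^{-\sigma}$.
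Put
\[
\rho=2^{-\lambda},\qquad \eta=2^{-\sigma-2\lambda},\qquad t=3(q+\lambda),\qquad B=q+\sigma+2\lambda+t,
\]
and let $d$ be the least odd integer with $d\ge3(\sigma+2\lambda)$.
The sizes of the programs below are bounded by a polynomial that does not depend on $s$.
We take $s$ above this polynomial and above $q+\sigma+2\lambda$.
Since $N\le q$, each use of (R2), and each use of (R1) with $\varepsilon\le t2^{-B}$, then costs at most $2\eta$.
We write $x\doteq y$ if $|x-y|=O(\eta)$, with an absolute implied constant.

\paragraph{Types}
A \emph{scale} is a power of two $W$ with $2^{-\sigma}\le W\le2$.
At scale $W$ we partition $[0,2W)$ into $128/\rho$ intervals of length $\rho W/64$, called \emph{cells}.
A \emph{mark} is a triple $(J,j,i)$, where $J$ is a cell and $1\le i\le j\le d$.
Its law is that of the $i$-th smallest of $j$ independent uniform points in $J$.

A \emph{type} $\tau$ consists of a scale $W$ and two marks at that scale, one for each $b\in\bits$.
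Its law $\mu_\tau$ on pairs $(x_0,x_1)$ is the product of the laws of the marks.
Let $M$ be the least power of two that is at least the number of types, so $M=2^{2\lambda}\poly(\lambda)$.
The \emph{capacity} of $\tau$ is
\[
\Lambda_\tau=\frac{\rho}{4MW}.
\]
We call $\tau$ \emph{small} if $\Lambda_\tau\ge1$, in which case $\Lambda_\tau$ is an integer power of two.

\paragraph{Dummies}
For each small type $\tau$ we introduce \emph{dummy labels} $(\tau,a)$ for $1\le a\le\Lambda_\tau$.
The types, the dummy labels and the genuine labels of sources are encoded as distinct queries to $F$.
From $F(\tau)$ we read a \emph{count} $\nu_\tau\in\{0,\dots,\Lambda_\tau-1\}$, which is uniform if $F(\tau)$ is.
The dummy $(\tau,a)$ is \emph{live} if $a\le\nu_\tau$.

For a label of either kind, we parse the answer of $F$ as a name followed by two lists, indexed by $b\in\bits$.
Each list holds $d$ numbers in $[0,1)$ with $B$ binary digits.
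For a genuine label $c$, let $\omega_b(c)$ be the median of list $b$.
For a dummy $(\tau,a)$ whose mark for $b$ is $(J,j,i)$, rescale the first $j$ numbers of list $b$ to $J$, and let $x_b(\tau,a)$ be the $i$-th smallest.

\paragraph{The noisy program}
A \emph{draw} from a source $X$ for the bit $b$ proceeds as follows.
\begin{enumerate}
\item With probability $1/2$, return $\bot$. We call this the \emph{spare branch}.
\item Otherwise call a test gate. If it returns $0$, sample $c$ from $X_b$ and select $c$.
\item If it returns $1$, toss a coin.
\begin{itemize}
\item On heads, choose a uniform bit $b'$, sample $c$ from $X_{b'}$, and select $c$ with probability $\omega_b(c)$.
\item On tails, choose a type, each with probability $1/M$.
If it is a small type $\tau$ of scale $W$, choose $a$ uniformly from $\{1,\dots,\Lambda_\tau\}$.
If $(\tau,a)$ is live, select it with probability $x_b(\tau,a)/(2W)$.
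\end{itemize}
\end{enumerate}
The draw returns the name of the selected label, or $\bot$ if no label is selected.
The program $\Pn[X]$ on input $v$ makes $t$ independent draws for the bit $\beta(v)$.
It outputs $Q(v,z)$ for the first result $z\ne\bot$, taking $z=0^q$ if there is none.
Unless stated otherwise its test gates are rare, so they return $1$ with probability $\rho$.

Fix $F$.
A direct calculation shows that a draw selects each genuine label and each live dummy with probability $x_b/2$.
For a dummy, $x_b$ is the number defined above.
For a genuine label it is
\begin{equation}\label{eq:x}
x_b(c)=(1-\rho)\,w_b(c)+\frac{\rho}{4}\,w(c)\,\omega_b(c)\ \le\ 1,
\qquad\text{where } w(c)=w_0(c)+w_1(c).
\end{equation}
The distribution of a draw is therefore determined by the names and these numbers.

\subsection{Changing One Label}

\begin{lemma}\label{lem:swap}
If the weights of $X'$ are those of $X$ with two labels $c,c'$ exchanged, then $p(\Pn[X])\doteq p(\Pn[X'])$.
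\end{lemma}

\begin{proof}
By (R2), we may replace $F(c)$ and $F(c')$ by independent uniform constants in both programs.
By~\eqref{eq:x}, for all $y,y'$ and all $F$, the programs $\Pn[X][c\mapsto y][c'\mapsto y']$ and $\Pn[X'][c\mapsto y'][c'\mapsto y]$ have the same output distributions.
Apply (R1) and average over $y,y'$.
\end{proof}

The next lemma is the heart of the paper.
Put $S=192\,dM/\rho^2=2^{4\lambda}\poly(\lambda)$.

\begin{lemma}\label{lem:one}
Suppose that $X$ and $X'$ have the same weights except at one label $c$, where they have weights $(w_0,w_1)$ and $(w_0',w_1')$.
Let $\delta=|w_0-w_0'|+|w_1-w_1'|$.
Then
\[
|p(\Pn[X])-p(\Pn[X'])|\le S\delta+O(\eta).
\]
\end{lemma}

\begin{proof}
For a pair $x=(x_0,x_1)$ of nonnegative reals and a name $z$, obtain a program $P_c(x,z)$ from $\Pn[X]$ by two changes.
First, a draw that samples $c$ from the source returns $\bot$.
Second, the spare branch returns $z$ with probability $\min(x_b,1)$, truncated to $B$ binary digits.
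For uniform $z$, define
\[
\Phi(x)=\Ex_z\,p(P_c(x,z))\in[0,1].
\]

\emph{Step 1: reduction to $\Phi$.}
Let $w=w_0+w_1$ and
\[
I_b=\bigl[(1-\rho)w_b,\ (1-\rho)w_b+\rho w/4\bigr].
\]
Let $\xi_b$ be the median of $d$ independent uniform points in $I_b$, independently for the two values of $b$, and put $\xi=(\xi_0,\xi_1)$.
Define $w'$, $I'_b$ and $\xi'$ in the same way from $X'$.
We claim that
\begin{equation}\label{eq:phi}
p(\Pn[X])\doteq\Ex\Phi(\xi)\qquad\text{and}\qquad p(\Pn[X'])\doteq\Ex\Phi(\xi').
\end{equation}
Use (R2) to replace $F(c)$ by a uniform constant $y$, and let $z$ be the name in $y$.
View the numbers in $y$ as truncations of uniform reals, and use the same reals to define $\xi$.
By~\eqref{eq:x}, for every $F$, the draws of $\Pn[X][c\mapsto y]$ and of $P_c(\xi,z)$ are within distance $2^{-B}$.
Rule (R1) with $\varepsilon=t2^{-B}$ gives the first claim.
The second follows in the same way, with the same function $\Phi$, because $X$ and $X'$ select every other label with the same probability.

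\emph{Step 2: a label of standard type is one more dummy.}
For a type $\tau$ of scale $W$, let $\Phi_\tau=\Ex_{x\sim\mu_\tau}\Phi(x)$.
We claim that
\begin{equation}\label{eq:type}
|\Phi_\tau-\Phi(0)|\le 4MW/\rho+O(\eta).
\end{equation}
The first term on the right is $1/\Lambda_\tau$, so the claim is trivial unless $\tau$ is small.

Let $\tau$ be small and write $\Lambda=\Lambda_\tau$.
For $0\le\nu\le\Lambda$, let $P^\nu(x,z)$ be $P_c(x,z)$ with the count of $\tau$ fixed to $\nu$, and put $\pi_\nu=p(P^\nu(0,0^q))$.
Applying (R2) to the query $\tau$, and then (R1), gives
\[
\Phi(0)\doteq\frac1\Lambda\sum_{\nu=0}^{\Lambda-1}\pi_\nu,
\qquad
\Phi_\tau\doteq\frac1\Lambda\sum_{\nu=0}^{\Lambda-1}\ \Ex_{x\sim\mu_\tau,\,z}\ p(P^\nu(x,z)).
\]
Now use (R2) in $P^{\nu+1}(0,0^q)$ to replace $F(\tau,\nu+1)$ by a uniform constant.
This gives the dummy $(\tau,\nu+1)$ a uniform name $z$ and, up to truncation, a pair $x$ with law $\mu_\tau$.
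The program $P^\nu(x,z)$ lacks this dummy, but returns $z$ from its spare branch with the same probability up to $2^{-B}$.
All other labels are treated alike by the two programs.
By (R1), the $\nu$-th term in the sum for $\Phi_\tau$ is therefore $\pi_{\nu+1}+O(\eta)$.
The difference of the two sums telescopes:
\[
\Phi_\tau-\Phi(0)\doteq(\pi_\Lambda-\pi_0)/\Lambda.
\]
This proves~\eqref{eq:type}.

\emph{Step 3: every label is a mixture of standard types.}
Let $W$ be any scale with $W/2\le w<2W$.
Then $I_b\subseteq[0,2W)$, and $I_b$ is at least eight cells long.
Assign to the $d$ points in $I_b$ the mark $(J,j,i)$, where $J$ is the cell containing their median, $j$ is the number of points in $J$, and $i$ is the rank of the median among those $j$ points.
The two marks form a random type.
Let $A$ be its distribution.

Condition on the cell in which each of the $2d$ points falls.
This determines the type $\tau$.
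If the cell of each median is contained in the corresponding $I_b$, then the points in that cell are independent and uniform in it, so $\xi$ has conditional law $\mu_\tau$.
Otherwise, for some $b$, more than half of the $d$ points lie in the first eighth of $I_b$ or more than half lie in the last eighth.
By Hoeffding's inequality this has probability at most $4e^{-9d/32}\le4\cdot2^{-d/3}\le4\eta$.
Hence
\begin{equation}\label{eq:mix}
\Ex\Phi(\xi)\doteq\sum_\tau A(\tau)\,\Phi_\tau,
\end{equation}
where the sum ranges over the types of scale $W$.

\emph{Step 4: comparison.}
If $w=w'=0$, then $\xi=\xi'=0$ and~\eqref{eq:phi} suffices.
Otherwise let $W$ be the scale with $W\le\max(w,w')<2W$.

Suppose first that $\delta\le W/2$.
Then both $w$ and $w'$ lie in $[W/2,2W)$, so Step~3 applies to both at scale $W$ and gives distributions $A$ and $A'$.
The left endpoints of $I_b$ and $I_b'$ differ by at most $\delta$, and the right endpoints by at most $2\delta$.
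The longer interval has length at least $\rho W/4$.
So the uniform distributions on them are within distance $12\delta/(\rho W)$.
The type is the same function of the $2d$ points in both cases, which gives $\Delta(A,A')\le24d\delta/(\rho W)$.
By~\eqref{eq:mix} and~\eqref{eq:type},
\begin{align*}
|\Ex\Phi(\xi)-\Ex\Phi(\xi')|
&\le\sum_\tau|A(\tau)-A'(\tau)|\cdot|\Phi_\tau-\Phi(0)|+O(\eta)\\
&\le\frac{48d\delta}{\rho W}\cdot\frac{4MW}{\rho}+O(\eta)=S\delta+O(\eta).
\end{align*}

Suppose next that $\delta>W/2$, so that $w,w'<4\delta$.
If $w>0$, apply Step~3 at the largest scale not exceeding $w$.
With~\eqref{eq:type}, this gives $|\Ex\Phi(\xi)-\Phi(0)|\le4Mw/\rho+O(\eta)$.
If $w=0$, the same bound holds because $\xi=0$.
The corresponding bound holds for $\xi'$.
The two expectations thus differ by at most $32M\delta/\rho+O(\eta)\le S\delta+O(\eta)$.

In both cases~\eqref{eq:phi} completes the proof.
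\end{proof}

\subsection{Chains of Sources}\label{sec:chains}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
We first relate $P$ to $\Pn$.
Let $Z$ be a proper source.
Let $Y$ be a source whose weights are either those of $Z$ or half of those of $Z$.
If the test gates of $\Pn[Y]$ never fire, each draw succeeds with probability at least $1/4$.
Conditioned on success, it returns the name of a sample of $Z_b$.
Since $(3/4)^t\le2^{-q-\lambda}$, rule (R1) and Lemma~\ref{lem:rare} give
\begin{equation}\label{eq:ends}
|p(P[Z])-p(\Pn[Y])|\le2^{-\lambda^\gamma}+2\cdot2^{-\lambda}.
\end{equation}

For (a), list all strings of length at most $\sigma_0$ as $c_1,\dots,c_m$, by length and then lexicographically.
Define sources $Y^0,\dots,Y^m$ as follows.
The circuit $Y_0^j$ samples from $X_0$ with probability $1/2$, and outputs $\bot$ otherwise.
The circuit $Y_1^j$ tosses a coin.
On heads it samples from $X_0$ and keeps the result if it is among $c_1,\dots,c_j$.
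On tails it samples from $X_1$ and keeps the result if it is among $c_{j+1},\dots,c_m$.
A result that is not kept becomes $\bot$.

The weights of $Y^0$ are half those of $X$, and the weights of $Y^m$ are half those of $(X_0,X_0)$.
The step from $Y^{j-1}$ to $Y^j$ changes only the label $c_j$, with $\delta=|w_0(c_j)-w_1(c_j)|/2$.
These amounts add up to $\Delta(X_0,X_1)\le2^{-5\lambda}$.

For (b), go through the pairs $(b,r)$ in lexicographic order.
At the step for $(b,r)$, change the output of the source on that pair from $f(b,r)$ to the label $(b,r)$.
The labels $(b,r)$ are not values of $f$, because they are too short.
Each intermediate source is described by $f$ and a counter, and the last source is $\Sep$.

If no other pair has the image $f(b,r)$, the step exchanges two labels, and Lemma~\ref{lem:swap} applies.
Otherwise we first change the output on $(b,r)$ to $\bot$, and then to the label $(b,r)$.
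These are two changes of a single label, each with $\delta=2^{-n}$.
At most $2^{n+1-5\lambda}$ pairs are of this second kind, so the amounts add up to at most $4\cdot2^{-5\lambda}$.

Both chains have at most $2^{\sigma+2}$ steps.
By Lemmas~\ref{lem:swap} and~\ref{lem:one}, the values of $p(\Pn[\cdot])$ at the two ends of either chain differ by at most
\[
4S\cdot2^{-5\lambda}+O(2^{\sigma}\eta)=\poly(\lambda)\,2^{-\lambda}.
\]
Applying~\eqref{eq:ends} at both ends gives a total of at most $\theta$ for large $\lambda$.
\end{proof}

\section{Sufficiency}\label{sec:suff}

We now prove that hardness of $\SZK$ yields homomorphic encryption.
We first derive the hiding theorem from robustness, and then build the schemes.

\subsection{From Entropy to Sources}

The next lemma uses the standard technique of flattening and hashing~\cite{HILL99,GV99}.

\begin{lemma}\label{lem:source}
There are a polynomial $n$ and a polynomial-time algorithm with the following property.
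Given $\lambda\ge2$, a circuit $C$ of size at most $\lambda$ and an integer $0\le k\le\lambda$, it outputs a proper source $X$ such that:
\begin{itemize}
\item if $H(C)\ge k+1$, then $X$ is almost injective with $n(\lambda)$ coins;
\item if $H(C)\le k-1$, then $\Delta(X_0,X_1)\le2^{-5\lambda}$.
\end{itemize}
\end{lemma}

\begin{proof}
Pad $C$ to have exactly $\lambda$ inputs.
Let $T=12\lambda^3$ and $h=T(\lambda-k)+1$.
For $r=(r_1,\dots,r_T)\in\bits^{T\lambda}$, write $C^T(r)=(C(r_1),\dots,C(r_T))$.
The coins of $X_b$ are $r$ and a uniform matrix $U\in\mathbb F_2^{h\times T\lambda}$.
Its output is
\[
\bigl(C^T(r),\ U,\ Ur+b\,e_1\bigr),
\]
where $e_1$ is the first unit vector.
Add further coins, copied to the output, so that there are exactly $n=T\lambda(T\lambda+2)$ coins.
Append zeros so that the output is longer than $n+1$ bits.

The logarithm of the size of the fibre of $C^T$ through $r$ is a sum of $T$ independent variables in $[0,\lambda]$, each with mean $\lambda-H(C)$.
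Call $r$ \emph{typical} if this sum is within $T/2$ of its mean.
This depends only on $C^T(r)$.
By Hoeffding's inequality it fails with probability at most $2e^{-6\lambda}\le2^{-6\lambda}$.

If $H(C)\ge k+1$, a typical fibre has size at most $2^{h-1-T/2}$.
Another preimage of the output must have the same $U$ and the same padding.
It must also have some $r'\ne r$ in the same fibre and some $b'$ with $U(r-r')=(b-b')e_1$.
Each of the at most $2^{h-T/2}$ choices of $(b',r')$ satisfies this with probability $2^{-h}$ over $U$.
The fraction of colliding inputs is thus at most $2^{-6\lambda}+2^{-T/2}\le2^{-5\lambda}$.

If $H(C)\le k-1$, a typical fibre has size at least $2^{h-1+T/2}$.
Given $C^T(r)$, the string $r$ is uniform on its fibre.
By the leftover hash lemma~\cite{HILL99}, the pair $(U,Ur)$ is then within $2^{-T/4}$ of uniform, and so is $(U,Ur+e_1)$.
Hence $\Delta(X_0,X_1)\le2^{-6\lambda}+2^{1-T/4}\le2^{-5\lambda}$.
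\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
Take $n$ from Lemma~\ref{lem:source}, and let $\sigma_0$ bound the size of the sources it produces.
Note that $g\ge8\theta$.
Given $(C,k)$, form the source $X$ and consider
\[
\Gamma=p(P[X])-p(P[(X_0,X_0)]).
\]
If $H(C)\le k-1$, then $|\Gamma|\le\theta\le g/8$ by Theorem~\ref{thm:robust}(a).

If $H(C)\ge k+1$, then $p(P[X])$ is within $\theta$ of $p(P[\Sep])$ by Theorem~\ref{thm:robust}(b).
Apply the same statement to the client in which $\beta$ is replaced by the constant $0$.
For that client, $P[X]$ and $P[\Sep]$ have the output distributions that $P[(X_0,X_0)]$ and $P[\Sh]$ have for the original client.
With (R1), it follows that $p(P[(X_0,X_0)])$ is within $2\theta$ of $p(P[\Sh])$.
Therefore $|\Gamma|\ge g-3\theta\ge5g/8$.

With the client, $D$ and an approximation of $g$ hardwired, we can estimate $\Gamma$ from $\poly(\lambda)/g^2$ samples, with error probability small enough for a union bound over all $(C,k)$.
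Fixing the coins gives a circuit that answers ``high'' if $H(C)\ge k+1$ and ``low'' if $H(C)\le k-1$.

Let $k^*$ be the least $k$ with answer ``low'', or $\lambda+1$ if there is none.
Then $k^*-2<H(C)<k^*+1$.
Given an instance of $\ED$, take four independent copies of each of its two circuits.
Their entropies differ by at least $4$, so comparing their values of $k^*$ decides the instance.
\end{proof}

For a fixed polynomial bound on the size of $D$, let $\varepsilon(\lambda)$ be the maximum of $|p(P[\Sep])-p(P[\Sh])|$ over all clients and distinguishers.
Put $L^*=2^{\lceil\log\lambda\rceil^2}$.

\begin{corollary}\label{cor:eps}
If $\SZK\not\subseteq\ioP$, then $\varepsilon$ is negligible.
Under the hypothesis of Theorem~\ref{thm:main}\textup{(2)}, $\varepsilon\le(L^*)^{-2}$ for all large $\lambda$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:ed}, there is $a>0$ such that instances of the hard problem of length $m=\lfloor\lambda^a\rfloor$ reduce to instances of $\ED$ of size at most $\lambda/4$.
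If the conclusion failed for infinitely many $\lambda$, Theorem~\ref{thm:hiding} would solve the hard problem at infinitely many lengths $m$.
The circuits would have size $\poly(m)$ in the first case and $2^{O(\log^2m)}$ in the second.
\end{proof}

\subsection{Erasing One Level}

We fix the parameters in the following order.
First, $n$ is given by Theorem~\ref{thm:hiding}.
Next, $(\Gen,\Enc,\Dec)$ is a public-key scheme with advantage at most $2^{-n-\lambda}$, whose coins and ciphertexts have length $\ell$.
An input $v=(\mathit{op},\ct,\ct')$ consists of the truth table of a binary gate and two ciphertexts, so $N=2\ell+4$.
For a secret key $\sk$, put
\[
\beta_{\sk}(v)=\mathit{op}\bigl(\Dec(\sk,\ct),\Dec(\sk,\ct')\bigr).
\]
Then $q$ is a polynomial bounding the sizes of $\beta_{\sk}$ and of the encryption circuit.
Last, $s\ge N+n+\lambda$ is large enough for Theorem~\ref{thm:hiding} and for the programs below.

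The program $E[\beta,\pk]$ on input $v$ computes $b=\beta(v)$, samples $u\in\bits^n$, and outputs
\[
\Enc\bigl(\pk,\,b;\ \name(b,u)\bigr).
\]
We write $E[0,\pk]$ when $\beta$ is the constant $0$.

\begin{lemma}\label{lem:level}
Let $\beta$ be a fixed circuit of size at most $q$, and let $\pk$ be a fresh public key.
A polynomial-size adversary distinguishes $(\pk,\obf{E[\beta,\pk]})$ from $(\pk,\obf{E[0,\pk]})$ with advantage at most $\varepsilon+O(2^{-\lambda})$.
\end{lemma}

\begin{proof}
For $0\le j\le2^n$, let $E^j$ be like $E[\beta,\pk]$, except that it encrypts $0$ in place of $b$ when $u<j$.
The coins are still $\name(b,u)$.
The programs $E^j$ and $E^{j+1}$ behave differently only when $(b,u)=(1,j)$.

By (R2), replace $F(1,j)$ by a uniform constant in both.
This constant is used only to form one ciphertext, which we hardwire by (R1) with $\varepsilon=0$.
It is a fresh encryption of $1$ in the first program and of $0$ in the second.
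Neither program needs the secret key belonging to $\pk$.
So the step costs $2^{-n-\lambda}+O(2^{N-s})$, and all $2^n$ steps together cost $O(2^{-\lambda})$.

For each fixed $\pk$, the program $E^{2^n}$ has the output distributions of $P[\Sep]$ for the client $(\beta,Q)$ with $Q(v,z)=\Enc(\pk,0;z)$.
For the same client, $P[\Sh]$ has the output distributions of $E[0,\pk]$.
Rule (R1) and the definition of $\varepsilon$ finish the proof.
\end{proof}

\subsection{The Two Schemes}

Both schemes follow the architecture of~\cite{CLTV15}.

\begin{theorem}\label{thm:leveled}
If $\SZK\not\subseteq\ioP$, then leveled FHE exists.
\end{theorem}

\begin{proof}
Generate independent pairs $(\pk_i,\sk_i)$ for $0\le i\le L$, and let
\[
\ek_i=\obf{E[\beta_{\sk_{i-1}},\pk_i]}\qquad(1\le i\le L).
\]
The public key is $(\pk_0,\ek_1,\dots,\ek_L)$ and the secret key is $\sk_L$.
Bits are encrypted under $\pk_0$.
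To evaluate a circuit, make it layered of depth exactly $L$ by inserting projection gates, and apply $\ek_i$ to each gate of layer $i$.
Every output of $\ek_i$ is an encryption under $\pk_i$ of the value of the gate.
So the scheme is perfectly correct, and the result has length $\ell$, whatever $L$ is.

For security, let game $j$ be the security game with $\ek_i$ replaced by $\obf{E[0,\pk_i]}$ for all $i>j$.
Game $L$ is the real game.
For $j\ge1$, everything in games $j$ and $j-1$ other than $\ek_j$ is independent of $(\pk_j,\sk_j)$.
Fix all of it as advice.
By Lemma~\ref{lem:level}, the two games differ by at most $\varepsilon+O(2^{-\lambda})$.
Game $0$ does not use $\sk_0$, so the advantage in it is negligible.
Since $L$ is polynomial, Corollary~\ref{cor:eps} completes the proof.
\end{proof}

\begin{theorem}\label{thm:unleveled}
Under the hypothesis of Theorem~\ref{thm:main}\textup{(2)}, unleveled FHE exists.
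\end{theorem}

\begin{proof}
We use the same scheme with $L^*$ levels, generated on demand.
Take two further puncturable pseudorandom functions $F'$ and $F''$.
Generate $(\pk_i,\sk_i)$ with coins $F'(i)$ and $\ek_i$ with coins $F''(i)$.
The public key consists of $\pk_0$ and an obfuscation of the suitably padded polynomial-size circuit $i\mapsto\ek_i$ on $\{1,\dots,L^*\}$.
This outer obfuscation, $F'$ and $F''$ are given advantage at most $2^{-\lambda}$.
The secret key is the key of $F'$.
Ciphertexts carry their level, and evaluation uses only as many levels as the circuit needs.
This is correct for every polynomial depth once $\lambda$ is large.

In game $j$, the outer circuit outputs $\obf{E[0,\pk_i]}$ on all inputs $i>j$.
For $j\ge1$, the outer circuits of games $j$ and $j-1$ use $F'(j)$ and $F''(j)$ only on input $j$.
Hardwire the output on that input, puncture both keys at $j$, and replace the two values by uniform strings.
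Then apply Lemma~\ref{lem:level} with the punctured keys as advice, and undo these changes.
Each step costs $\varepsilon+O(2^{-\lambda})$.

In game $0$ the outer circuit does not use $F'(0)$.
Puncturing there makes $\pk_0$ a fresh key whose secret key is unused.
By Corollary~\ref{cor:eps}, the total advantage is $O(L^*(\varepsilon+2^{-\lambda}))$, which is negligible.
\end{proof}

\section{Necessity}\label{sec:nec}

The remaining direction is known~\cite{BL13,LV16} and does not use Assumption~\ref{ass}.
We give the argument in the form that matches our definitions.

\begin{theorem}\label{thm:nec}
If leveled FHE exists, then $\SZK\not\subseteq\ioP$.
\end{theorem}

\begin{proof}
Consider the following promise problem $\Pi$.
The input is a circuit, padded to any length, that samples a pair $(y,a)$ with $y$ a bit.
The task is to decide whether $H(y\mid a)=0$ or $H(y\mid a)\ge1/2$.
Comparing eight copies of $(y,a)$ with eight copies of $a$ and two uniform bits reduces $\Pi$ to $\ED$.
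So $\Pi\in\SZK$.

Take $L=\lambda$, and let $\ell$ bound the length of evaluated ciphertexts.
Let $m$ be the least power of two with $m\ge8(\ell+1)$.
Fix a public key and a bitwise encryption of an index $i\in\{1,\dots,m\}$.
For $x\in\bits^m$, let $a(x)$ be the result of homomorphically evaluating the selector circuit $i\mapsto x_i$, which has depth $O(\log m)$.

For uniform $x$, correctness gives $H(x_i\mid a)=0$.
On the other hand,
\[
\sum_{j=1}^m\bigl(1-H(x_j\mid a)\bigr)\le m-H(x\mid a)=H(a)\le\ell+1.
\]
So at most $m/4$ indices $j$ have $H(x_j\mid a)<1/2$.

Suppose that $\Pi$ has polynomial-size circuits at infinitely many lengths.
By padding, for infinitely many $\lambda$ we can run such a circuit on the sampler of $(x_j,a(x))$.
It always reports entropy zero when the encrypted index is $j$.
When the encrypted index is $1$ and $j$ is uniform, it does so with probability at most $1/4$.
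Hence, for some $j$, it distinguishes encryptions of $j$ and of $1$ with advantage at least $3/4$.
A hybrid argument over the $\log m$ bits of the index contradicts security.
\end{proof}

Theorems~\ref{thm:leveled}, \ref{thm:unleveled} and~\ref{thm:nec} together prove Theorem~\ref{thm:main}.

\section{Conclusion}\label{sec:concl}

Given subexponentially secure obfuscation and one-way functions, leveled fully homomorphic encryption is equivalent to the worst-case hardness of statistical zero knowledge.
In that setting, the obstacle identified in~\cite{BL13,BDV17} is the only one.
Two questions remain.
Our unleveled scheme needs quasi-polynomial hardness, because the reduction to $\SZK$ is used once for every level, and we do not know whether polynomial hardness is enough.
Our hybrid arguments also rely on subexponential security, and it would be interesting to know whether the characterization holds for polynomially secure obfuscation.

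\end{document}
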